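\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tb}{\overline{\mathfrak{t}}}
\newcommand{\gp}{\mathfrak{g}_\perp}

\title{Blowing up semistable K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for the existence of extremal metrics on the blowup of an arbitrary compact K\"ahler manifold at finitely many points, when the exceptional divisors are small. No extremal metric is assumed to exist on the manifold or on a degeneration of it. It suffices that the manifold be relatively semistable, and that the points have positive Chow weight along every nontrivial geodesic ray on which the K-energy has slope zero. The corresponding weak inequalities are necessary. We also settle the borderline case when it is caused by holomorphic vector fields that keep the points apart. This contains Sz\'ekelyhidi's theorem on blowups of extremal manifolds.
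\end{abstract}
\maketitle

\section{Introduction}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $m\ge2$, let $p=(p_1,\ldots,p_n)$ be distinct points, and fix $a_1,\ldots,a_n>0$. We ask whether the blowup $\pi:\Bl_pM\to M$ has an extremal metric in the class
\[ \alpha_\epsilon=\pi^*[\omega]-\epsilon\big(a_1[E_1]+\ldots+a_n[E_n]\big) \]
for small $\epsilon>0$, where the $E_i$ are the exceptional divisors.

For extremal $\omega$ the problem goes back to Arezzo-Pacard~\cite{AP} and Arezzo-Pacard-Singer~\cite{APS}. Sz\'ekelyhidi~\cite{Sz12} reduced their conditions to relative stability of $p$. In \cite[Theorem 1]{Sz15} he reached strictly semistable points: if $n=1$, $m>2$ and the extremal field vanishes at $p$, then it is enough that $p$ be relatively stable after the moment map is perturbed by a small multiple of its Laplacian. For $n=1$ and all $m\ge 2$, Dervan-Sektnan~\cite{DS} showed that existence is equivalent to relative K-stability of the blowup. They also allow projective manifolds $M$ with a smooth extremal degeneration whose deformations are unobstructed. Boucksom-Jonsson-Trusiani~\cite{BJT} treat by a variational method the blowups that are invariant under a maximal torus of $M$, assuming that the K-energy of $M$ is coercive.

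Each of these results starts from an extremal metric on a smooth manifold. The obstructions of Stoppa~\cite{Sto} and Stoppa-Sz\'ekelyhidi~\cite{SS}, however, only require $M$ to be relatively K-semistable, which is much weaker. The K\"ahler-Einstein degeneration of a K-semistable Fano manifold can be singular \cite[Section 5.10]{Book}, and Tian-Zhang~\cite{TZ} give a K-semistable surface whose K-energy is not even bounded below. Our aim is to remove the hypothesis on $M$.

Let $T$ be a maximal compact torus in the group of automorphisms of $M$ fixing every $p_i$, and take $\omega$ to be $T$-invariant. By a \emph{ray} we mean a nonconstant geodesic ray $(\ell_t)_{t\ge0}$ of normalized $T$-invariant potentials of finite energy, with $\ell_0=0$. Let $F(\ell)$ be the slope at infinity of the K-energy relative to $T$. In coordinates $z$ centered at $x\in M$ put
\[ w_x(\ell)=\lim_{N\to\infty}\lim_{t\to\infty}\frac1t\sup_{|z|\le e^{-Nt}}\ell_t, \]
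and define the Chow weight of $p$ by
\begin{equation}\label{eq:W}
W_p(\ell)=\sum_i a_i^{m-1}w_{p_i}(\ell)-I_\kappa(\ell_1).
\end{equation}
The last term is defined in Section~\ref{sec:stab}. It makes $W_p$ vanish on the rays generated by $T$, and it is zero if $T$ is trivial. We order pairs of numbers lexicographically.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be any compact K\"ahler manifold of dimension $m\ge 2$.
\begin{enumerate}
\item If $(F(\ell),W_p(\ell))>(0,0)$ for every ray $\ell$ not generated by $T$, then $\Bl_pM$ has an extremal metric in $\alpha_\epsilon$ for all sufficiently small $\epsilon>0$.
\item If $(F(\ell),W_p(\ell))<(0,0)$ for some ray $\ell$, then for all sufficiently small $\epsilon>0$ there is no extremal metric in $\alpha_\epsilon$.
\end{enumerate}
\end{thm}

The hypothesis of (1) is in fact equivalent to coercivity of the K-energy of the blowup with a constant of order $\epsilon^{m-1}$, see Remark~\ref{rem:sharp}.

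We turn to the borderline case. Let $G\supset T$ be a compact connected group of holomorphic Hamiltonian isometries commuting with $T$, and let $G^c$ be its complexification. Write $\tb$ for the Hamiltonians of $T$, including the constants, and $\gp$ for the Hamiltonians of $G$ that are $L^2$-orthogonal to $\tb$. For $h\in\gp$ and $q\in\overline{G^c\cdot p}\subset M^n$, let $q^h$ be the limit of $q$ under the upward gradient flow of $h$. The ray generated by $h$ has weight
\[ W_q(h)=\sum_i a_i^{m-1}h(q_i^h), \]
and $q$ is \emph{semistable} if $W_q(h)\ge0$ for all $h\in\gp$. Consider the following condition.
\begin{itemize}
\item[$(*)$] All rays have $F\ge0$, and $p$ is semistable. Every semistable $q\in\overline{G^c\cdot p}$ consists of distinct points, and has $W_q(\ell)>0$ for each ray $\ell$ with $F(\ell)=0$ that is not generated by $G$.
\end{itemize}

\begin{thm}\label{thm:border}
Assume $(*)$. There is an $\epsilon_0>0$ such that for each $\epsilon\in(0,\epsilon_0)$ the following are equivalent:
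\begin{enumerate}
\item $\Bl_pM$ has an extremal metric in $\alpha_\epsilon$,
\item for every nonzero $h\in\gp$ with $W_p(h)=0$, the Futaki invariant $\Fut_\epsilon(p^h,h)$ of $h$ on $(\Bl_{p^h}M,\alpha_\epsilon)$, relative to $T$, is positive.
\end{enumerate}
\end{thm}

These invariants are given by the explicit formula \eqref{eq:Fut}. Let $\sigma$ be the $L^2$-projection of the scalar curvature $\mathbf{s}(\omega)$ onto $\tb$. Expanding the formula gives the following.

\begin{cor}\label{cor:second}
Assume $(*)$, and suppose that
\[ W'_p(h):=\sum_i a_i^m\big((m-2)\Delta h-\sigma h\big)(p_i^h)>0 \]
for every nonzero $h\in\gp$ with $W_p(h)=0$. Then $\alpha_\epsilon$ contains an extremal metric for all sufficiently small $\epsilon>0$.
\end{cor}

If $\omega$ is extremal, $\mathbf{s}(\omega)\in\tb$, $n=1$ and $G$ is as large as possible, then $(*)$ says only that $p$ is semistable. For $m>2$, Corollary~\ref{cor:second} then becomes \cite[Theorem 1]{Sz15}, as we check in Section~\ref{sec:extremal}. In this special case the description by Futaki invariants is due to \cite{Sz15,DS}.

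For Fano manifolds the criterion can be checked with valuations. For a valuation $v$, let $A(v)$ be its log discrepancy and $S(v)$ its expected vanishing order with respect to $-K_M$. Put
\[ \Lambda_x(v)=\sup\{v(s)/k\,:\,k\ge1,\ s\in H^0(M,-kK_M),\ s(x)\ne0\}. \]

\begin{cor}\label{cor:Fano}
Let $M$ be a K-semistable Fano manifold and $[\omega]=c_1(M)$. Suppose that $\sum_ia_i^{m-1}(\Lambda_{p_i}(v)-S(v))>0$ for every nontrivial valuation with $A(v)=S(v)<\infty$. Then $\alpha_\epsilon$ contains a constant scalar curvature metric for all sufficiently small $\epsilon>0$.

The hypothesis holds for a single very general point whenever the K-polystable degeneration $M_0$ of $M$, which may be singular, has a torus as its connected automorphism group.
\end{cor}

For smooth $M_0$ with automorphism group $\mathbf{C}^*$, the existence of a suitable point was shown in \cite{DS}.

Section~\ref{sec:stab} collects what we need about rays and their weights. Section~\ref{sec:comp} contains the main analytic result, Theorem~\ref{thm:comp}, which compares the K-energies of $M$ and of its blowup, and Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:proofmain}. Theorem~\ref{thm:border} and the corollaries are proved in Section~\ref{sec:blow}.

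\section{Relative stability}\label{sec:stab}
\subsection{The K-energy and geodesic rays}
We write $dd^c=\frac{i}{2\pi}\partial\overline\partial$, $\omega_u=\omega+dd^cu$ and $V=\int\omega^m$. For a volume form $\nu$ let $\Ric(\nu)=-dd^c\log\nu$. Let $\tr_u$ be the trace with respect to $\omega_u$, so that $\Delta_u=\tr_udd^c$ and $\mathbf{s}(\omega_u)=\tr_u\Ric(\omega_u^m)$.

If $h$ is the Hamiltonian of a holomorphic Killing field, define $X_h$ by $\iota_{X_h}\omega=d^ch$. This is a positive multiple of $\nabla h$, and we denote its flow by $g^h_t$. For invariant $u$, the Hamiltonian with respect to $\omega_u$ is $h_u=h+X_hu$, which has the same range as $h$.

Let $h\in\tb$ and let $\beta$ be a closed $(1,1)$-form. On $T$-invariant K\"ahler potentials we have functionals, vanishing at $0$, with variations
\begin{gather*}
\delta I_h=\int\delta u\,h_u\,\omega_u^m,\qquad \delta I^\beta=m\int\delta u\,\beta\wedge\omega_u^{m-1},\\
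\delta\cM=-\int\delta u\,(\mathbf{s}(\omega_u)-\sigma_u)\,\omega_u^m.
\end{gather*}
The relative K-energy $\cM$ is $T^c$-invariant. If $\omega_u^m=V\mu$, then for any volume form $\nu$ the Chen-Tian formula reads
\begin{equation}\label{eq:CT}
\cM(u)=V\int\log\frac\mu\nu\,d\mu-I^{\Ric(\nu)}(u)+I_\sigma(u)+\text{const}.
\end{equation}

Let $\cE$ be the space of $T$-invariant $\omega$-psh functions of finite energy with $I_1=0$, with Darvas's metric $d_1$. Geodesics are always psh geodesics. If $g\in\mathrm{Aut}_0(M)$ commutes with $T$, write $g^*\omega=\omega_{\psi_g}$ with $\psi_g\in\cE$. Then $u\mapsto u^g=\psi_g+g^*u$ is an isometry of $\cE$. We use the following known facts, both on $M$ and on its blowups.

\begin{itemize}
\item[(K1)] \cite{BB,BDL,He,AJL} The functionals $I_h$ and $I^\beta$ extend continuously to $\cE$, and are bounded in absolute value by $C(d_1(0,u)+1)$. Moreover $I_h$ is Lipschitz, and affine along geodesics. The extension of $\cM$ by \eqref{eq:CT} is lower semicontinuous and convex along geodesics. Each $u\in\cE$ is a limit of smooth K\"ahler potentials $u_j\in\cE$ with $\cM(u_j)\to\cM(u)$.
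\item[(K2)] \cite{BBEGZ,BDL} Bounded subsets of $\cE$ on which $\cM$ is bounded above are relatively compact. The distance between two geodesics is convex in time, and limits of geodesics are geodesics.
\item[(K3)] \cite{Dar}, \cite[Section 1.2]{BJT} Up to factors depending only on $m$, the distance $d_1(u,v)$ equals $\int|u-v|(\omega_u^m+\omega_v^m)$. If $u,v,w$ are within distance $R$ of $0$, then $\int|u-v|\,\omega_w^m\le Cd_1(u,v)^{c}R^{1-c}$ with $c=2^{-m}$.
\item[(K4)] \cite{CC,He,AJL} If $T$ is a maximal torus of the reduced automorphism group, then $[\omega]$ contains an extremal metric if and only if there are $c,C>0$ with $\cM(u)\ge c\inf_{g\in T^c}d_1(0,u^g)-C$ for all smooth K\"ahler potentials $u\in\cE$. See the introduction of \cite{BJT} for this formulation.
\end{itemize}
In particular $F(\ell)=\lim\cM(\ell_t)/t$ exists, and $\cM(\ell_t)\le tF(\ell)$.

\begin{lem}\label{lem:sublinear}
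If $F\ge0$ on all rays, then for each $\eta>0$ there is a $C_\eta$ such that $\cM\ge-\eta\, d_1(0,\cdot)-C_\eta$ on $\cE$.
\end{lem}
\begin{proof}
Otherwise there are $u_j$ with $\cM(u_j)\le-\eta\, d_1(0,u_j)-j$, and $d_1(0,u_j)\to\infty$ by \eqref{eq:CT} and (K1). Along the unit speed geodesics from $0$ to $u_j$ we have $\cM\le-\eta t$. By (K2) and Arzel\`a-Ascoli they subconverge to a ray with $F\le-\eta$.
\end{proof}

\subsection{Chow weights}
Let $P\subset M^n$ be the product of the components of the fixed locus $M^T$ containing the $p_i$. Elements of $\tb$ are constant on these components. Define $\kappa\in\tb$ by requiring $\int\kappa h\,\omega^m=\sum a_i^{m-1}h(p_i)$ for all $h\in\tb$. For $q\in P$ put
\[ \cC_q(u)=\sum_ia_i^{m-1}u(q_i)-I_\kappa(u), \]
and define $W_q$ by \eqref{eq:W}.

Suppose that $\omega=dd^c\rho$ in a chart $\{|z|<2\}$ and that $\ell$ is a geodesic. Then $(z,\zeta)\mapsto(\rho+\ell_{\mathrm{Re}\,\zeta})(e^{-N\zeta}z)$ is psh, so
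\begin{equation}\label{eq:convex}
t\mapsto\sup_{|z|\le e^{-Nt}}(\rho+\ell_t)\quad\text{is convex.}
\end{equation}
Thus the inner limit in the definition of $w_x$ exists. It decreases with $N$, so $w_x(\ell)\in[-\infty,\infty)$ is well defined and independent of the coordinates.

Evaluation at a point is not lower semicontinuous on $\cE$. The next lemma is our substitute.

\begin{lem}\label{lem:limit}
Let $u_j\in\cE$ be continuous, $R_j\to\infty$, and $q^j\to q$ in $P$. Suppose that the geodesics $\ell^j:[0,R_j]\to\cE$ from $0$ to $u_j$ converge at each time to a ray $\ell$, and that $\cC_{q^j}(u_j)\le o(R_j)$. Suppose also that for each $\eta>0$ there is an $N$ such that, for large $j$,
\[ |u_j(x)-u_j(y)|\le\eta R_j\quad\text{whenever }d(x,y)\le e^{-NR_j}. \]
Then $W_q(\ell)\le0$.
\end{lem}
\begin{proof}
Fix $\eta$, and take charts at the $q_i$ with $\omega=dd^c\rho_i$. By \eqref{eq:convex} and (K1), the function
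\[ f_j(t)=\sum_ia_i^{m-1}\sup_{|z-z(q^j_i)|\le e^{-(N+1)t}}(\rho_i+\ell^j_t)-I_\kappa(\ell^j_t) \]
is convex. We have $f_j(0)\le C$ and $f_j(R_j)\le C\eta R_j$ for large $j$, so $f_j(t)\le C+C\eta t$. The supremum of a psh function over a ball is its essential supremum, and so it is lower semicontinuous under $L^1$ convergence. The same bound therefore holds for $\ell$ and $q$. Hence $W_q(\ell)\le C\eta$.
\end{proof}

\subsection{A finite dimensional problem}
Let $G$ be as in the introduction. The ray generated by a Hamiltonian $h$ of $G$ with mean zero is
\[ \psi_{g_t^h}=\int_0^th\circ g_s^h\,ds. \]
It has speed $\|h\|_{L^1}$, and at time $t$ its Lipschitz constant is at most $Ce^{Ct}$. So $w_x=\lim_t h(g_t^hx)$, which gives the formula for $W_q(h)$ in the introduction. Along this ray $\cM$ is linear, with slope $-\int h(\mathbf{s}(\omega)-\sigma)\omega^m$.

For $q\in P$ and $g\in G^c$ let $k_q(g)=\cC_q(\psi_g)$. Then
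\begin{equation}\label{eq:cocycle}
k_q(g'g)=k_q(g)+k_{gq}(g'),
\end{equation}
and $k_q$ vanishes on $G$ and on $T^c$. It is the Kempf-Ness function of the moment map on $P$ given by $\langle\mathsf{m}(q),h\rangle=\sum a_i^{m-1}h(q_i)$ for $h\in\gp$. It is convex on $G\backslash G^c$, and it is bounded below exactly when $q$ is semistable \cite{GRS}.

Fix a small $b>0$, to be chosen in the next lemma. We call $(q,u)\in P\times\cE$ \emph{reduced} if
\begin{equation}\label{eq:reduced}
k_q(g)+b\,d_1(\psi_g,u)\ge b\,d_1(0,u)\quad\text{for all }g\in G^c.
\end{equation}

\begin{lem}\label{lem:reduce}
Let $p$ be semistable, and let $Q$ be the closure of $\{gp:k_p(g)\le1\}$. Then $Q$ consists of semistable points. If $b$ is small enough, then for every $u\in\cE$ there is a $g\in G^c$ such that $k_p(g)\le1$ and $(gp,u^{g^{-1}})$ is reduced. We can take $g=g_1^hs$ with $h\in\gp$ and $s\in T^c$.
\end{lem}
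\begin{proof}
By \eqref{eq:cocycle} and continuity, $k_q\ge\inf k_p-1$ for all $q\in Q$. This gives the first claim.

Next we show that $k_q\ge-1$ whenever $|\mathsf{m}(q)|$ is small enough. The downward gradient flow of $k_q$ projects to that of a multiple of $f=|\mathsf{m}|^2$ on $P$. Along it $k_q$ decreases at the rate $f$, and tends to its infimum by convexity. Where $f$ is small, the \L ojasiewicz inequality \cite{Ler} gives $-df/dt\ge cf^{\theta}$ for some $\theta<2$. So the total decrease is $\int f\,dt\le Cf(q)^{2-\theta}$.

Now let $g$ minimize the proper function $k_p(g)+b\,d_1(\psi_g,u)$. This function is invariant under left multiplication by $G$, so we can take $g$ of the stated form. Put $q=gp$. By \eqref{eq:cocycle} the pair $(q,u^{g^{-1}})$ is reduced. In particular $k_q(g')\ge-b\,d_1(0,\psi_{g'})$ for all $g'$, and so $|\mathsf{m}(q)|\le Cb$. For small $b$ we get $k_p(g)=-k_q(g^{-1})\le1$.
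\end{proof}

\section{The comparison theorem}\label{sec:comp}
\subsection{Preliminary discussion}
With no extremal metric on $M$ there is nothing to glue, so we estimate the K-energy directly. As in Berman~\cite{Ber} and Boucksom-Jonsson~\cite{BJ}, we regard it as a function of the volume form. One measure determines both a metric on the blowup and a potential on $M$. The two K-energies should differ by a multiple of $\epsilon^{m-1}\cC_p$, as Stoppa~\cite{Sto} found for a fixed test-configuration. We need the error to be smaller than $\epsilon^{m-1}$ times the entropy, uniformly in the measure.

This is achieved in two steps. The error is controlled by the supremum of the logarithm of the density. That supremum can in turn be brought down to a multiple of the entropy, because cutting off the density at that height lowers the K-energy. Both steps use a Green's function estimate, proved with an auxiliary Monge-Amp\`ere equation in the manner of Chen-Cheng~\cite{CC} and Guo-Phong-Song-Sturm~\cite{GPSS}. What matters here is that it is linear in the entropy and in the logarithm of the density. The final argument by contradiction and compactness follows the pattern of \cite{BJT}.

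\subsection{Remaining cases}
Our results leave open the case in which some rays have $(F,W_p)=(0,0)$, none is negative, and $(*)$ fails. This happens if such a ray is not generated by a vector field, or if points collide in a semistable limit. The error in Theorem~\ref{thm:comp} may then be as large as the term that decides the question. For one point and a smooth extremal degeneration, this case is treated in \cite{DS}.

\subsection{The metric $\omega_\epsilon$ on the blowup}
For $x\in M^T$ choose a $T$-invariant function $\lambda_x\le0$ as follows. Cover $M^T$ by finitely many charts $z$ in which $T$ acts unitarily, cut off the functions $\log|z-z(x)|^2$, average them with a partition of unity in the variable $x$, and subtract a constant. Then $dd^c\lambda_x\ge-C\omega$.

Let $q$ range over a compact set $Q\subset P$ of tuples of distinct points, and write $Y=Y_q=\Bl_qM$. We omit $\pi^*$ from the notation. On $Y$ we have $dd^c\lambda_{q_i}=\theta_i+[E_i]$, where $\theta_i\ge-C\omega$ is smooth and is positive on $E_i$. Put
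\[ \gamma=\sum a_i\lambda_{q_i},\qquad\omega_\tau=\omega+\tau\sum a_i\theta_i,\qquad\nu=e^{-(m-1)\sum\lambda_{q_i}}\omega^m. \]
For $0<\tau\le\tau_0$ the form $\omega_\tau\in\alpha_\tau$ is K\"ahler, depends smoothly on $q$, and satisfies $\omega_\tau\ge(1-C_0\tau)\omega\ge\omega/2$. Its volume is $V_\tau=V-\tau^m\sum a_i^m$. The measure $\nu\ge\omega^m$ is a smooth volume form on $Y$, we have $\nu/\omega^m\in L^r(M)$ for some $r>1$, and
\[ \Ric(\nu)=\Ric(\omega^m)+(m-1)\sum\theta_i\ge-C\omega_\tau. \]
Constants will be independent of $q\in Q$, $\tau$ and $\epsilon$, unless a subscript shows otherwise. We write $\omega_{\tau,\phi}=\omega_\tau+dd^c\phi$, and we lift $h\in\tb$ to the Hamiltonian $h+\tau X_h\gamma$ of $\omega_\tau$.

Let $f\in\tb$, let $h$ be a Hamiltonian of $G$ with $X_h$ vanishing at $q$, and put $\epsilon_i=a_i\epsilon$. For a choice of $\gamma$ that is also invariant under the Killing field of $h$, the lifts satisfy
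\begin{equation}\label{eq:int}
\begin{aligned}
\int_Yh\,\mathbf{s}(\omega_\epsilon)\,\omega_\epsilon^m&=\int_Mh\,\mathbf{s}(\omega)\,\omega^m-\sum_i\big(m(m-1)\epsilon_i^{m-1}h+(m-2)\epsilon_i^m\Delta h\big)(q_i),\\
\int_Yhf\,\omega_\epsilon^m&=\int_Mhf\,\omega^m-\sum_iJ_{\epsilon_i}(h,f)(q_i),
\end{aligned}
\end{equation}
where
\[ J_e(h,f)=e^mhf+e^{m+1}\frac{h\Delta f+f\Delta h}{m+1}+e^{m+2}\frac{\Delta h\,\Delta f+\langle dd^ch,dd^cf\rangle}{(m+1)(m+2)}, \]
and the bracket is the trace of the product of the two Hermitian endomorphisms. The first formula is in \cite[Section 4.2]{Sz15}, with a different normalization of $dd^c$. The second expresses that blowing up removes from the Duistermaat-Heckman measure the image of $m!\,dy$ on the simplex $\{y_j\ge0,\ \sum y_j\le\epsilon_i\}$. On this simplex $h=h(q_i)+\sum w_jy_j$, where the $w_j$ are the eigenvalues of $dd^ch$ at $q_i$, and similarly for $f$; compare \cite{DS}.

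By \eqref{eq:int}, the projection $\sigma_\epsilon\in\tb$ of the scalar curvature of $Y$ does not depend on $q$, and
\begin{equation}\label{eq:sigma}
\sigma_\epsilon=\sigma-m(m-1)\epsilon^{m-1}\kappa+O(\epsilon^m).
\end{equation}

We need two properties of $\omega_\tau$-psh functions $\phi$. In a chart centered at $q_i$, the function $\phi+C|z|^2$ is subharmonic on the proper transform of each line through the origin. So for small $\delta>0$,
\begin{equation}\label{eq:lines}
\sup_{|z|\le \delta}\phi\le\sup_{|z|=\delta}\phi+C\delta^2.
\end{equation}
It follows that $\phi+\tau\gamma\le\phi$ is an $\omega$-psh function on $M$ with supremum at least $\sup\phi-C$. The uniform Skoda estimate \cite{GZ} and H\"older's inequality then give a $c>0$ such that
\begin{equation}\label{eq:Skoda}
\int e^{-c\phi}\,\nu\le C\qquad\text{if }\sup\phi=0,\quad 0\le\tau\le\tau_0.
\end{equation}
When $\tau=0$ we always work on $M$.

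For a probability measure $\mu$ put
\[ \Ent(\mu)=\int\log\frac\mu\nu\,d\mu,\qquad H(\mu)=1+\int\log_+\frac\mu\nu\,d\mu. \]
These differ by a bounded amount. Splitting the integral according to whether $c|\phi|\le2\log(\mu/\nu)$, we get from \eqref{eq:Skoda} that
\begin{equation}\label{eq:Young}
\int(\sup\phi-\phi)\,d\mu\le CH(\mu).
\end{equation}

We call $\mu$ \emph{smooth} if it is a smooth positive $T$-invariant volume form on $Y$ of mass one. By Yau's theorem there is then a potential $\phi$ with $\omega_{\epsilon,\phi}^m=V_\epsilon\mu$. We write $\cM_\epsilon(\mu)$, or $\cM_{\epsilon,q}(\mu)$, for its relative K-energy based at $\omega_\epsilon$. By Ko\l odziej~\cite{Kol} there is also a continuous $u_\mu\in\cE$ on $M$ with $\omega_{u_\mu}^m=V\mu$. By \eqref{eq:Young}, both normalized potentials are within distance $CH(\mu)$ of $0$.

\subsection{The K-energy of the blowup}\label{sec:proofmain}
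We can now state the main estimate. Its proof occupies Sections~\ref{sec:sup} to \ref{sec:trunc}.

\begin{thm}\label{thm:comp}
There are constants $C,C_\epsilon$, and a function $e(\epsilon)$ tending to $0$ with $\epsilon$, such that the following hold for all $q\in Q$, all small $\epsilon>0$ and all smooth $\mu$ on $Y_q$.
\begin{itemize}
\item[(a)] If $\mu\le e^L\nu$ with $L\ge1$, then
\[ \big|\cM_\epsilon(\mu)-\cM(u_\mu)-m(m-1)\epsilon^{m-1}\cC_q(u_\mu)\big|\le e(\epsilon)\epsilon^{m-1}L+C_\epsilon. \]
\item[(b)] There is a smooth $\mu'\le e^{CH(\mu)}\nu$ such that $D=\cM_\epsilon(\mu)-\cM_\epsilon(\mu')\ge0$ and
\[ d_1(u_\mu,u_{\mu'})\le CD,\qquad\Ent(\mu)-\Ent(\mu')\le CD. \]
\end{itemize}
Part (b) also holds when no point is blown up, with $Y=M$, $\nu=\omega^m$ and $\cM_\epsilon=\cM$.
\end{thm}

We will also use two facts proved along the way, in Lemmas~\ref{lem:sup} and \ref{lem:modulus}. If $\mu\le e^L\nu$ with $L\ge1$, then $\osc u_\mu\le CL$. Moreover for each $\eta>0$ there is an $N$, independent of $\mu$ and $L$, such that
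\begin{equation}\label{eq:modulus}
|u_\mu(x)-u_\mu(y)|\le\eta L+1\quad\text{if }d(x,y)\le e^{-NL}.
\end{equation}

\begin{prop}\label{prop:coercive}
Assume $(*)$, and let $Q$ and $b$ be as in Lemma~\ref{lem:reduce}. There are $c,\epsilon_0>0$ such that for $\epsilon<\epsilon_0$,
\[ \cM_{\epsilon,q}(\mu)\ge c\,\epsilon^{m-1}H(\mu)-C_\epsilon \]
whenever $q\in Q$, $\mu$ is smooth and $(q,u_\mu)$ is reduced.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:comp} and \eqref{eq:CT} we have $\cM_{\epsilon,q}\ge-CH-C_\epsilon$. So if the claim fails, there are $\epsilon_j\to0$, points $q^j\to q$ in $Q$, and smooth $\mu_j$ with $(q^j,u_{\mu_j})$ reduced, such that
\[ \cM_{\epsilon_j,q^j}(\mu_j)\le j^{-1}\epsilon_j^{m-1}H_j. \]
Here $H_j=H(\mu_j)$ may be taken as large as we like once $\epsilon_j$ is chosen.

Let $\mu_j'$ and $D_j$ be given by Theorem~\ref{thm:comp}(b), and write $u_j=u_{\mu_j}$, $u_j'=u_{\mu_j'}$. Then $\osc u_j'\le CH_j$. Taking $H_j$ large, part (a) gives
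\[ \cM(u_j')+m(m-1)\epsilon_j^{m-1}\cC_{q^j}(u_j')+D_j\le o(\epsilon_j^{m-1}H_j), \]
and Lemma~\ref{lem:sublinear} gives $\cM(u_j')\ge-\epsilon_j^mH_j$. Since $D_j\ge0$ and $|\cC_{q^j}(u_j')|\le CH_j$, we conclude that
\[ \cC_{q^j}(u_j')\le o(H_j),\qquad\cM(u_j')\le o(H_j),\qquad D_j=o(H_j). \]
Hence $d_1(u_j,u_j')=o(H_j)$ and $\Ent(\mu_j')\ge H_j-o(H_j)$. As $\nu\ge\omega^m$, formula \eqref{eq:CT} and (K1) force $d_1(0,u_j')\ge cH_j$. Thus $R_j=d_1(0,u_j)$ is comparable to $H_j$.

Parametrize by $[0,R_j]$ the geodesics from $0$ to $u_j$ and to $u_j'$. At time $t$ they are at distance $o(1)t$, and $\cM\le o(1)t$ on the second. By (K2), after passing to a subsequence, both converge to a unit speed ray $\ell$ with $F(\ell)\le0$. Lemma~\ref{lem:limit} applies to $u_j'$ by \eqref{eq:modulus}, so $W_q(\ell)\le0$. By $(*)$, the ray $\ell$ is generated by $G$, say $\ell_t=\psi_{g_t}$.

Finally, apply \eqref{eq:reduced} to $(q^j,u_j)$ with $g=g_t$. For fixed $t$ we have $d_1(\ell_t,u_j)\le R_j-t+o(1)$, so in the limit $k_q(g_t)\ge bt$. Then $W_q(\ell)\ge b>0$, which is a contradiction.
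\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypothesis of (1) is $(*)$ for $G=T$, and then $Q=\{p\}$. Since $\cM_\epsilon$ is $T^c$-invariant, Lemma~\ref{lem:reduce} and Proposition~\ref{prop:coercive} give
\begin{equation}\label{eq:coercive}
\cM_\epsilon(\mu)\ge c\,\epsilon^{m-1}\inf_{g\in T^c}H(g_*\mu)-C_\epsilon
\end{equation}
for all smooth $\mu$. The connected automorphism group of $Y_p$ is that of $(M,p)$, so $T$ is a maximal torus for $Y_p$. Thus (K4) provides an extremal metric.

For (2), take $\ell$ of unit speed and let $t\ge1$. By (K1) there is a smooth $v_t$ with $d_1(v_t,\ell_t)\le1$ and $\cM(v_t)\le tF(\ell)+1$. Its entropy is at most $Ct$. Theorem~\ref{thm:comp}(b), applied on $M$, gives $u_t\in\cE$ with $\omega_{u_t}^m\le e^{Ct}\omega^m$ and
\begin{equation}\label{eq:ut}
\cM(u_t)+c\,d_1(u_t,v_t)\le tF(\ell)+1.
\end{equation}
Add a small multiple of $\nu$ to $\omega_{u_t}^m$ and normalize, to get a smooth measure $\mu_t$ on $Y_p$. By the stability theorem of \cite{Kol} and dominated convergence, we can arrange that $u_{\mu_t}$ is within $1$ of $u_t$, both uniformly and in K-energy. By Theorem~\ref{thm:comp}(a),
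\begin{equation}\label{eq:upper}
\cM_\epsilon(\mu_t)\le tF(\ell)+\epsilon^{m-1}\big(m(m-1)\cC_p(u_t)+Ce(\epsilon)t\big)+C_\epsilon.
\end{equation}
We have $|\cC_p(u_t)|\le Ct$. So if $F(\ell)<0$, then $\cM_\epsilon$ is unbounded below for small $\epsilon$.

We may therefore assume that all rays have $F\ge0$, and that $F(\ell)=0>W_p(\ell)$. Lemma~\ref{lem:sublinear} and \eqref{eq:ut} give $d_1(u_t,\ell_t)=o(t)$. Fix $\eta>0$ and a large $N$, and let $B$ be the coordinate ball of radius $e^{-Nt}$ about $p_i$. By \eqref{eq:Young}, the normalized volume form of $B$ has a potential within distance $C_Nt$ of $0$. By (K3), the average of $|u_t-\ell_t|$ over $B$ is then $o(t)$. With \eqref{eq:modulus} this yields
\[ u_t(p_i)\le\sup_B\ell_t+C\eta t+o(t). \]
Also $I_\kappa(u_t)=tI_\kappa(\ell_1)+o(t)$. Hence $\limsup\cC_p(u_t)/t\le W_p(\ell)<0$, and by \eqref{eq:upper} the K-energy $\cM_\epsilon$ is again unbounded below for small $\epsilon$. In both cases (K4) excludes an extremal metric.
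\end{proof}

\begin{rem}\label{rem:sharp}
Conversely, if \eqref{eq:coercive} holds for all small $\epsilon$ with a fixed $c>0$, then so does the hypothesis of (1). By (2) we need only exclude a ray $\ell$, not generated by $T$, with $F(\ell)=W_p(\ell)=0$. For such a ray the argument above gives $\cM_\epsilon(\mu_t)\le Ce(\epsilon)\epsilon^{m-1}t+o(t)$. The distance from $\ell_t$ to the orbit $T^c\cdot0$ is convex in $t$, vanishes at $t=0$, and is not identically zero. So $\inf_{g}H(g_*\mu_t)\ge c't$ for large $t$, which contradicts \eqref{eq:coercive} for small $\epsilon$.
\end{rem}

\subsection{Uniform estimates for potentials}\label{sec:sup}
No invariance is needed in this subsection or the next. We use Ko\l odziej's theorem~\cite{Kol}: a measure of mass $V$ on $M$ with density bounded in $L^{r'}$, $r'>1$, has a continuous potential with bounded oscillation. We fix $r'\in(1,r)$.

We also use the following consequence of the comparison and domination principles \cite{GZ}. If $\phi,v$ are $\omega_\tau$-psh, $\phi$ is bounded, and $c<1$, then
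\begin{equation}\label{eq:dom}
\omega_{\tau,\phi}^m\le c\,\omega_{\tau,v}^m\ \text{ on }\{\phi<v\}\quad\Longrightarrow\quad\phi\ge v.
\end{equation}
Here $v$ need not be bounded, as it can be replaced by $\max(v,\inf\phi-1)$.

\begin{lem}\label{lem:sup}
Let $0\le\tau\le\tau_0$, and let $\phi$ be a continuous $\omega_\tau$-psh function with $\omega_{\tau,\phi}^m=V_\tau\mu$, where $\mu\le e^L\nu$ and $L\ge1$. Then $\osc\phi\le CL$, and for every $\eta>0$,
\[ \osc\phi\le\eta L+C_\eta H(\mu). \]
\end{lem}
\begin{proof}
Normalize $\sup\phi=0$ and put $A=\{\phi<-k\}$. Let $\delta\in(0,1/2]$, and suppose that $(2/\delta)^m\mu(A)\le1$. We can then solve
\[ \omega_w^m=(2/\delta)^mV_\tau\mathbf{1}_A\,\mu+c_0\,\omega^m,\qquad\sup w=0, \]
on $M$, for a suitable constant $c_0\in[0,1]$. Since $\omega_\tau+dd^c(\delta w)\ge\delta\omega_w$, we get $\phi\ge\delta w-k$ from \eqref{eq:dom}.

First take $\delta=1/2$. By \eqref{eq:Skoda} and H\"older's inequality, the density of $\mathbf{1}_A\mu$ has $L^{r'}$ norm at most $Ce^{L-c'k}$. So for $k=CL$ the construction applies and $w\ge-C$. This proves the first bound.

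For general $\delta$, \eqref{eq:Young} allows us to take $k=C\delta^{-m}H(\mu)$. The first bound, applied to $w$, gives $\osc w\le C(L+|\log\delta|)$. Thus $\osc\phi\le C\delta(L+|\log\delta|)+C\delta^{-m}H(\mu)$, and we choose $\delta$ small.
\end{proof}

\begin{lem}\label{lem:modulus}
The estimate \eqref{eq:modulus} holds.
\end{lem}
\begin{proof}
Write $u=u_\mu$, normalized so that $-CL\le u\le0$, and let $\delta=e^{-NL}$ with $N$ large. We regularize $u$ as in B\l ocki-Ko\l odziej~\cite{BK}. Take finitely many coordinate balls $B_\alpha\Subset B_\alpha'\Subset B_\alpha''$, with the $B_\alpha$ covering $M$ and $\omega=dd^c\rho_\alpha$ on $B_\alpha''$. For $z\in B'_\alpha$ let
\[ S_\alpha(z,s)=\sup_{B(z,s)}(\rho_\alpha+u). \]
This is convex and increasing in $\log s$, with oscillation at most $CL$. So changing $s=\delta$ by a bounded factor changes $S_\alpha$ by at most $C/N$.

It follows that the $\omega$-psh functions $u_\alpha=S_\alpha(\cdot,\delta)-\rho_\alpha$ differ by at most $C/N$ on overlaps. Let $\chi_\alpha$ be a cutoff function supported in $B_\alpha'$ and equal to $1$ on $B_\alpha$. For a large fixed $C'$, the function
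\[ U=\max_\alpha\,(u_\alpha+C'N^{-1}\chi_\alpha) \]
is continuous and $(1+C/N)\omega$-psh on $M$, and $|U|\le CL$.

We claim that $A=\{U>u+1\}$ has volume at most $CL\delta$. The function $f=S_\alpha(z,3\delta)-\rho_\alpha-u$ is nonnegative and superharmonic on $B(z,3\delta)$, and $f(z')\le C/N$ for some $z'\in\overline{B(z,\delta)}$. As $B(z,\delta)\subset B(z',2\delta)$, the mean of $f$ on $B(z,\delta)$ is at most $C/N$. So at each $z\in A$, for some $\alpha$, the mean of $\rho_\alpha+u$ on $B(z,\delta)$ exceeds its value at $z$ by at least $1/2$. This excess is nonnegative, and by Fubini's theorem its integral over $B'_\alpha$ is at most $CL\delta$. The claim follows.

The density of $\mathbf{1}_A\mu$ therefore has $L^{r'}$ norm at most $Ce^L(L\delta)^{c}\le e^{-c'N}$. For large $N$ we can solve $\omega_w^m=(2N)^mV\mathbf{1}_A\mu+c_0\omega^m$ with $c_0\in[0,1]$ and $-C\le w\le0$. For suitable constants $C_1,C_2$, the function
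\[ v=(1-C_1/N)U+w/N-C_2L/N-1 \]
satisfies $\omega_v\ge\omega_w/N$ and $v\le U-1$. By \eqref{eq:dom} we have $u\ge v\ge U-CL/N-1$. Hence $u(y)\le u(x)+CL/N+1$ whenever $d(x,y)\le\delta/C$. Increasing $N$ gives \eqref{eq:modulus}.
\end{proof}

\begin{lem}\label{lem:close}
Let $\mu\le e^L\nu$ be smooth, $L\ge1$, and $u=u_\mu$. Let $\omega_{\tau,\phi_\tau}^m=V_\tau\mu$, normalized by $\int(\phi_\tau+\tau\gamma-u)\,d\mu=0$. Then for small $\tau$,
\[ u-C\tau L\le\phi_\tau\le u-\tau\gamma+C\tau L, \]
and $\phi_\tau\to u$ uniformly on $Y$ as $\tau\to0$.
\end{lem}
\begin{proof}
Adding a constant to both functions, we may assume $\sup u=0$. Let $k$ be a $\mu$-median of $\phi_\tau-u$, and put $A_\pm=\{\pm(\phi_\tau-u-k)>0\}$. Solve
\[ \omega_{w_\pm}^m=V\big(1+\mathbf{1}_{A_\pm}-\mu(A_\pm)\big)\mu,\qquad\sup w_\pm=0, \]
on $M$. Then $\omega_{w_\pm}^m\ge\frac32V\mu$ on $A_\pm$, and $u,w_\pm\ge-CL$ by Lemma~\ref{lem:sup}. With $\delta=C_1\tau$, consider
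\begin{align*}
v_-&=(1-C_0\tau)\big((1-\delta)u+\delta w_-\big)+k-C_2\tau L&&\text{on }Y,\\
v_+&=(1-\delta)(\phi_\tau+\tau\gamma-k)+\delta w_+-C_2\tau L&&\text{on }M.
\end{align*}
These are $\omega_\tau$-psh and $\omega$-psh respectively. Let $c=(3/2)^{1/m}-1$. The mixed Monge-Amp\`ere inequality \cite{Din} gives
\begin{align*}
\omega_{\tau,v_-}^m&\ge(1-C_0\tau)^m(1+c\delta)^mV\mu&&\text{on }A_-,\\
\omega_{v_+}^m&\ge(1+c\delta)^mV_\tau\mu&&\text{on }A_+.
\end{align*}
For large $C_1$ the coefficients of $\mu$ both exceed $V$. If $C_2$ is then chosen large, we have $\{\phi_\tau<v_-\}\subset A_-$, and also $\{u<v_+\}\subset A_+$ because $\gamma\le0$. So \eqref{eq:dom} gives $\phi_\tau\ge v_-$ and $u\ge v_+$. This means that
\[ u+k-C\tau L\le\phi_\tau\le u+k-\tau\gamma+C\tau L. \]
By \eqref{eq:Young} we have $\int|\gamma|\,d\mu\le CL$, so integrating against $\mu$ shows that $|k|\le C\tau L$.

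The estimate gives uniform convergence away from the $E_i$, and a uniform lower bound everywhere. The upper bound near $E_i$ follows from \eqref{eq:lines} and the continuity of $u$.
\end{proof}

\subsection{The Green's function}
\begin{lem}\label{lem:Green}
Let $\omega_{\tau,\phi}$ be a K\"ahler metric with $\omega_{\tau,\phi}^m=V_\tau\mu$, where $\mu\le e^L\nu$ and $L\ge1$. For each $\eta>0$ there is a $C_\eta$ such that the following hold with $B=\eta L+C_\eta H(\mu)$, for all smooth $v$ with $\int v\,d\mu=0$:
\begin{enumerate}
\item $\int|v|\,d\mu\le B\int|\Delta_\phi v|\,d\mu$,
\item if $\Delta_\phi v\ge-1-\tr_\phi\omega_\tau$, then $v\le B$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\eta$ is arbitrary, we may absorb constant factors into $B$. We first show that
\begin{equation}\label{eq:median}
\Delta_\phi f\ge-1,\quad\mu(f>k)\le1/2\quad\Longrightarrow\quad f\le k+B.
\end{equation}
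Take a smooth $\chi:Y\to[0,1]$ equal to $0$ on $\{f\le k\}$ and to $1$ on $\{f\ge k+1\}$. Solve $\omega_{\tau,w}^m=(1+\chi-\int\chi\,d\mu)\,\omega_{\tau,\phi}^m$. On $\{f\ge k+1\}$ the inequality of arithmetic and geometric means gives
\[ \Delta_\phi(w-\phi)\ge m\big((3/2)^{1/m}-1\big)>1/3. \]
So $f+3(w-\phi)$ attains its maximum where $f<k+1$. By Lemma~\ref{lem:sup}, both $w$ and $\phi$ have oscillation at most $B$, and \eqref{eq:median} follows.

Applying \eqref{eq:median} to $\pm f/2$, with $k$ a median, we see that $|\Delta_\phi f|\le2$ implies $\osc f\le B$. Given a smooth $\zeta$ with $|\zeta|\le1$, solve $\Delta_\phi f=\zeta-\int\zeta\,d\mu$. Then
\[ \int v\zeta\,d\mu=\int f\Delta_\phi v\,d\mu\le B\int|\Delta_\phi v|\,d\mu, \]
which proves (1).

In (2) we have $\Delta_\phi(v-\phi)\ge-m-1$ and $\osc\phi\le B$, so it is enough to treat the case $\Delta_\phi v\ge-1$. Then $\int|\Delta_\phi v|\,d\mu\le2$. By (1) we get $\mu(v>4B)\le1/2$, and \eqref{eq:median} finishes the proof.
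\end{proof}

\subsection{Varying the K\"ahler class}
\begin{proof}[Proof of Theorem~\ref{thm:comp}(a)]
Let $u$ and $\phi_\tau$ be as in Lemma~\ref{lem:close}. Then $|u|,|\phi_\tau|\le CL$, and $\phi_\tau$ is smooth in $\tau>0$. Since $H(\mu)\le L+1$, we can take $B=CL$ in Lemma~\ref{lem:Green}.

\emph{Step 1.} Let $\beta$ be a closed $(1,1)$-form on $M$ and $h\in\tb$. Write $\mathcal{F}_\tau=I^\beta+I_h$ for the functional on $(Y,\omega_\tau)$, and $\mathcal{F}_0$ for the one on $M$. We claim that
\begin{equation}\label{eq:energy}
|\mathcal{F}_\epsilon(\phi_\epsilon)-\mathcal{F}_0(u)|\le C(\epsilon^mL+\epsilon).
\end{equation}

The differential of $\mathcal{F}_\tau$ at $\phi$ is the measure
\[ \Omega(\phi)=m\beta\wedge\omega_{\tau,\phi}^{m-1}+h_{\tau,\phi}\,\omega_{\tau,\phi}^m,\qquad h_{\tau,\phi}=h+X_h(\phi+\tau\gamma). \]
Its total variation is bounded, so the $\mathcal{F}_\tau$ are uniformly Lipschitz in the supremum norm. For a fixed smooth invariant K\"ahler potential $v$ on $M$ we have $\mathcal{F}_\tau(v)\to\mathcal{F}_0(v)$. Approximating $u$ uniformly by such $v$, we deduce from Lemma~\ref{lem:close} that $\mathcal{F}_\tau(\phi_\tau)\to\mathcal{F}_0(u)$ as $\tau\to0$. It remains to bound the derivative in $\tau$.

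The linearization of $\Omega$ at $\phi$ is the formally self-adjoint operator
\[ \mathcal{P}_\phi f=d(d^cf\wedge\Theta_\phi),\qquad\Theta_\phi=m(m-1)\beta\wedge\omega_{\tau,\phi}^{m-2}+m\,h_{\tau,\phi}\,\omega_{\tau,\phi}^{m-1}. \]
Off the $E_i$, the form $\Omega(\phi)$ depends only on $\phi+\tau\gamma$. So by the Poincar\'e-Lelong formula, at fixed $\phi$ we have
\[ \partial_\tau\Omega(\phi)=\mathcal{P}_\phi\gamma-\sum a_i[E_i]\wedge\Theta_\phi. \]
Since $\beta$ vanishes on $E_i$, the last term has total variation $O(\tau^{m-1})$. Now $\mathcal{F}_\tau(\phi)=\int_0^1\!\int\phi\,\Omega(s\phi)\,ds$. For $|\phi|\le CL$ this gives
\begin{align*}
(\partial_\tau\mathcal{F}_\tau)(\phi)&=\int_0^1\!\!\int\gamma\,\mathcal{P}_{s\phi}\phi\,ds+O(\tau^{m-1}L)\\
&=\int\gamma\,\big(\Omega(\phi)-\Omega(0)\big)+O(\tau^{m-1}L).
\end{align*}
Therefore
\[ \frac{d}{d\tau}\mathcal{F}_\tau(\phi_\tau)=\int(\dot\phi_\tau+\gamma)\,\Omega(\phi_\tau)+O(\tau^{m-1}L+1). \]

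Write $\Omega(\phi_\tau)=(c_\tau+\Delta_{\phi_\tau}f)\,\omega_{\tau,\phi_\tau}^m$, with $c_\tau$ constant and $\int f\,d\mu=0$. Then $|\Delta_{\phi_\tau}f|\le C(1+\tr_{\phi_\tau}\omega_\tau)$, so $|f|\le CL$ by Lemma~\ref{lem:Green}. Differentiating the normalization and the equation of $\phi_\tau$ gives $\int(\dot\phi_\tau+\gamma)\,d\mu=0$ and
\[ m\,dd^c(\dot\phi_\tau+\gamma)\wedge\omega_{\tau,\phi_\tau}^{m-1}=\dot V_\tau\,\mu+m\sum a_i[E_i]\wedge\omega_{\tau,\phi_\tau}^{m-1}. \]
Hence
\[ \int(\dot\phi_\tau+\gamma)\,\Omega(\phi_\tau)=m\sum a_i\int_{E_i}f\,\omega_{\tau,\phi_\tau}^{m-1}=O(\tau^{m-1}L). \]
Integrating over $\tau\in(0,\epsilon)$ proves \eqref{eq:energy}.

\emph{Step 2.} Let $\phi=\phi_\epsilon$. From $\theta_i=dd^c\lambda_{q_i}-[E_i]$ we obtain
\[ I^{\theta_i}(\phi)=\int\lambda_{q_i}(\omega_{\epsilon,\phi}^m-\omega_\epsilon^m)-m\int_0^1\!\!\int_{E_i}\phi\,\omega_{\epsilon,s\phi}^{m-1}\,ds. \]
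Substitute this into \eqref{eq:CT} on $Y$. The terms $\int\lambda_{q_i}d\mu$ cancel against those in the entropy. Up to a constant bounded by $C_\epsilon$, we find that
\begin{align*}
\cM_\epsilon(\mu)&=V_\epsilon\int\log\frac{\mu}{\omega^m}\,d\mu-I^{\Ric(\omega^m)}(\phi)+I_{\sigma_\epsilon}(\phi)\\
&\qquad+m(m-1)\sum_i\int_0^1\!\!\int_{E_i}\phi\,\omega_{\epsilon,s\phi}^{m-1}\,ds.
\end{align*}
The first integral is $O(L)$ by \eqref{eq:Young}, and $V-V_\epsilon=O(\epsilon^m)$. So by \eqref{eq:sigma} and \eqref{eq:energy}, the first line equals
\[ \cM(u)-m(m-1)\epsilon^{m-1}I_\kappa(u)+O(\epsilon^mL+1). \]
For the second line, combine Lemma~\ref{lem:close}, \eqref{eq:modulus}, and \eqref{eq:lines} with radius $e^{-NL}/C$. This gives
\[ |\phi-u(q_i)|\le(\eta+C\epsilon N)L+C\quad\text{on }E_i. \]
The volume of $E_i$ is $(a_i\epsilon)^{m-1}$. The result follows by letting $\eta\to0$ so slowly with $\epsilon$ that $\epsilon N\to0$.
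\end{proof}

\subsection{Truncating the volume form}\label{sec:trunc}
\begin{proof}[Proof of Theorem~\ref{thm:comp}(b)]
Write $\mu=e^f\nu$ and $H=H(\mu)$. Fix a smooth convex function $\vartheta$ with $\vartheta(x)=0$ for $x\le-1$ and $\vartheta(x)=x$ for $x\ge1$. For $k\ge2H+1$ put
\[ f_k=k-\vartheta(k-f)\le\min(f,k),\qquad\mu_k=Z_k^{-1}e^{f_k}\nu, \]
where $Z_k$ makes the mass one. We have $f_k=f$ on $\{f\le k-1\}$, and this set has $\mu$-measure at least $1/2$. So $1/2\le Z_k\le1$, which gives $\mu_k\le2\mu$, $\mu_k\le2e^k\nu$ and $H(\mu_k)\le CH$. For large $k$ we have $\mu_k=\mu$.

The function $\chi_k=\partial_kf_k$ is nonnegative, and $k-1\le f_k\le k$ on its support. With $b_k=\int\chi_k\,d\mu_k$ we have $\partial_k\mu_k=(\chi_k-b_k)\mu_k$. Since $-C\le\int f_k\,d\mu_k\le2H$,
\begin{equation}\label{eq:dEnt}
(k-1-2H)b_k\le\frac{d}{dk}\Ent(\mu_k)=\int f_k(\chi_k-b_k)\,d\mu_k\le Ckb_k.
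\end{equation}

Let $\phi_k$ be the potential of $\mu_k$ in $\alpha_\epsilon$, so that $\Delta_{\phi_k}\dot\phi_k=\chi_k-b_k$. Define $v_k$ by
\[ \Delta_{\phi_k}v_k=\tr_{\phi_k}\Ric(\nu)-(\sigma_\epsilon)_{\phi_k},\qquad\int v_k\,d\mu_k=0. \]
Then $\mathbf{s}(\omega_{\epsilon,\phi_k})-(\sigma_\epsilon)_{\phi_k}=\Delta_{\phi_k}(v_k-f_k)$, and so
\[ \frac{d}{dk}\cM_\epsilon(\mu_k)=V_\epsilon\int(f_k-v_k)(\chi_k-b_k)\,d\mu_k. \]
We have $\Ric(\nu)\ge-C\omega_\epsilon$, and $\sigma_\epsilon$ is bounded. Lemma~\ref{lem:Green}(2), with $\eta$ small, therefore gives $v_k\le k/4+CH$. Thus
\[ \int v_k(\chi_k-b_k)\,d\mu_k=\int v_k\chi_k\,d\mu_k\le(k/4+CH)b_k. \]
Together with \eqref{eq:dEnt} this shows that
\[ \frac{d}{dk}\cM_\epsilon(\mu_k)\ge\frac12V_\epsilon\,kb_k\qquad\text{for }k\ge k_0:=C'H. \]
Take $\mu'=\mu_{k_0}$. Then $\int_{k_0}^\infty kb_k\,dk\le CD$, and the bound on the entropy follows from \eqref{eq:dEnt}.

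For the distance, fix any small $\tau>0$, and let $\phi_{\tau,k}$ be the potential of $\mu_k$ in $\alpha_\tau$, normalized by $I_1=0$. Then $\partial_k\phi_{\tau,k}$ has $\mu_k$-mean zero, so Lemma~\ref{lem:Green}(1) gives $\int|\partial_k\phi_{\tau,k}|\,d\mu_k\le Ckb_k$. The path therefore has $d_1$-length at most $CD$. By (K3),
\[ \int|\phi_{\tau,\infty}-\phi_{\tau,k_0}|\,d(\mu+\mu')\le CD. \]
As $\tau\to0$, these two potentials converge uniformly to $u_\mu$ and $u_{\mu'}$, by Lemma~\ref{lem:close} and \eqref{eq:energy} applied to $I_1$. Using (K3) again gives $d_1(u_\mu,u_{\mu'})\le CD$.

When no point is blown up, Lemmas~\ref{lem:sup} and \ref{lem:Green} and the argument above apply with $\omega_\tau=\omega$, and no limit is needed.
\end{proof}

\section{Relative stability of blowups}\label{sec:blow}
\subsection{Futaki invariants on blowups}
Assume $(*)$. For $h\in\gp$, the rays generated by $h$ and $-h$ both have $F\ge0$, so $\int h\,\mathbf{s}(\omega)\,\omega^m=0$. Suppose that $X_h$ vanishes at a tuple $q$ of distinct points. By \eqref{eq:int}, the relative Futaki invariant $-\int_{Y_q}h(\mathbf{s}-\sigma_\epsilon)\omega_\epsilon^m$ is then
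\begin{equation}\label{eq:Fut}
\Fut_\epsilon(q,h)=\sum_i\Big(m(m-1)\epsilon_i^{m-1}h+(m-2)\epsilon_i^m\Delta h-J_{\epsilon_i}(h,\sigma_\epsilon)\Big)(q_i).
\end{equation}
We use this formula to define $\Fut_\epsilon(q,h)$ for all $q\in P$ and $h\in\gp$.

\begin{lem}\label{lem:monotone}
For all small $\epsilon$, and all $q\in P$ and $h\in\gp$, the function $t\mapsto\Fut_\epsilon(g_t^hq,h)$ is nondecreasing.
\end{lem}
\begin{proof}
The second covariant derivative of a Killing field is the curvature tensor applied to the field. So $|\nabla dd^ch|\le C|\nabla h|$, and the same holds for $\sigma_\epsilon$. In particular $\sigma_\epsilon$ and $dd^c\sigma_\epsilon$ are parallel along $M^T$. The derivative of the $i$-th term of \eqref{eq:Fut} along $X_h$ is therefore at least $(c\epsilon^{m-1}-C\epsilon^m)|\nabla h|^2$.
\end{proof}

\subsection{The K-energy along the orbit}
Let $Q$ be as in Lemma~\ref{lem:reduce}. By $(*)$ it consists of tuples of distinct points. Write $\mu^0_q$ for the normalized volume form of $\omega_\epsilon$ on $Y_q$. If $gp\in Q$, then $g$ induces a $T$-equivariant biholomorphism $Y_p\to Y_{gp}$. The cocycle property of the K-energy gives
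\begin{equation}\label{eq:split}
\cM_{\epsilon,p}(\mu)=\Psi_\epsilon(g)+\cM_{\epsilon,gp}(g_*\mu),\qquad\Psi_\epsilon(g):=\cM_{\epsilon,p}(g^*\mu^0_{gp}).
\end{equation}

\begin{lem}\label{lem:Psi}
Fix a small $\epsilon$ and any $\eta>0$. There is a $C_{\epsilon,\eta}$ such that for all unit $h\in\gp$ and all $R\ge0$ with $k_p(g_R^h)\le1$,
\[ \Big|\Psi_\epsilon(g_R^h)-\int_0^R\Fut_\epsilon(g_t^hp,h)\,dt\Big|\le\eta R+C_{\epsilon,\eta}. \]
\end{lem}
\begin{proof}
By convexity of $k_p$, the points $g_t^hp$ lie in $Q$ for $0\le t\le R$. By \eqref{eq:split} we have $\frac{d}{dt}\Psi_\epsilon(g_t^h)=\Phi(g_t^hp,h)$, where
\[ \Phi(q,h)=\frac{d}{dt}\Big|_{t=0}\cM_{\epsilon,q}\big((g_t^h)^*\mu^0_{g_t^hq}\big). \]
The function $\Phi$ is continuous, since the reference metrics depend smoothly on $q$. If $X_h$ vanishes at $q$, then $\Phi(q,h)$ is the derivative of the K-energy along a holomorphic flow on $Y_q$, and so it equals $\Fut_\epsilon(q,h)$. By compactness, for $q\in Q$ and unit $h$,
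\[ |\Phi(q,h)-\Fut_\epsilon(q,h)|\le\eta+C_{\epsilon,\eta}\sum_i|\nabla h|^2(q_i). \]
The integral of $|\nabla h|^2$ along a gradient line is at most $C\osc h$, and the result follows.
\end{proof}

If $W_p(h)=0$, then $k_p(g_t^h)\le0$ for all $t\ge0$, by convexity. So the whole flow line and its limit $p^h$ lie in $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Fix $\epsilon$ so small that Proposition~\ref{prop:coercive} and Lemma~\ref{lem:monotone} apply. In this proof constants may depend on $\epsilon$.

$(2)\Rightarrow(1)$: We claim that there are $c,C>0$ with
\begin{equation}\label{eq:Psi}
\Psi_\epsilon(g_R^h)\ge cR-C\qquad\text{if }h\in\gp,\ |h|=1,\ k_p(g_R^h)\le1.
\end{equation}
If not, there are such $h_j\to h$ and $R_j\to\infty$ with $\Psi_\epsilon(g_{R_j}^{h_j})\le o(R_j)$. By convexity $k_p(g_t^h)\le1$ for all $t\ge0$, so $W_p(h)=0$. Lemmas~\ref{lem:monotone} and \ref{lem:Psi} give $\Fut_\epsilon(g_t^hp,h)\le0$ for each $t$. Letting $t\to\infty$ contradicts (2).

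Let $\mu$ be smooth on $Y_p$, and apply Lemma~\ref{lem:reduce} to $u_\mu$. After translating $\mu$ by an element of $T^c$, we can take $g=g_R^h$ with $|h|=1$. Since $u_{g_*\mu}=u_\mu^{g^{-1}}$, Proposition~\ref{prop:coercive}, \eqref{eq:split} and \eqref{eq:Psi} give
\[ \cM_{\epsilon,p}(\mu)\ge c\,\big(R+H(g_*\mu)\big)-C. \]
The pullbacks by $g_t^h$ of the reference metrics on $Y_{g_t^hp}$, for $0\le t\le R$, form a path on $Y_p$ starting at $\omega_\epsilon$. Its $d_1$-speed is bounded, because $Q$ is compact. Its endpoint is within distance $CH(g_*\mu)$ of the metric determined by $\mu$. So this metric is within distance $C(R+H(g_*\mu))$ of $\omega_\epsilon$, and (K4) gives (1).

$(1)\Rightarrow(2)$: Suppose that $h\ne0$, $W_p(h)=0$ and $\Fut_\epsilon(p^h,h)\le0$. Put $\mu_t=(g_t^h)^*\mu^0_{g_t^hp}$. By Lemma~\ref{lem:Psi} we have $\cM_{\epsilon,p}(\mu_t)\le o(t)$. By (K4) and \eqref{eq:CT} there are $s_t\in T^c$ with $H(s_t^*\mu_t)=o(t)$. So the potential of $s_t^*\mu_t$ on $M$ is at distance $o(t)$ from $0$. This potential stays a bounded distance from $\psi_{g_t^hs_t}$. But $d_1(0,\psi_{g_t^hs_t})=\|th+f_t\|_{L^1}$ for some $f_t\in\tb$, and this is at least $ct$, a contradiction.
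\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:second}]
By \eqref{eq:Fut} and \eqref{eq:sigma}, uniformly for unit $h\in\gp$,
\[ \Fut_\epsilon(p^h,h)=m(m-1)\epsilon^{m-1}W_p(h)+\epsilon^mW_p'(h)+O(\epsilon^{m+1}). \]
As in Lemma~\ref{lem:monotone}, for small $\delta\ge0$ the function $W_p+\delta W_p'$ is an increasing limit of continuous functions of $h$. Hence it is lower semicontinuous. It follows that $\{|h|=1,\ W_p(h)=0\}$ is compact, and that $W_p'$ has a positive lower bound on it. Theorem~\ref{thm:border} now applies for small $\epsilon$.
\end{proof}

\subsection{Extremal manifolds}\label{sec:extremal}
Suppose that $\omega$ is extremal and that $\nabla\mathbf{s}(\omega)$ vanishes at the $p_i$. By Calabi's structure theorem, the connected group of reduced automorphisms commuting with $\nabla\mathbf{s}(\omega)$ is the complexification $K^c$ of the Hamiltonian isometry group $K$. After moving $p$ in its $K^c$-orbit, we may assume that $T\subset K$ and $\sigma=\mathbf{s}(\omega)$. Let $G$ be the connected centralizer of $T$ in $K$.

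By He~\cite{He}, the functional $\cM$ is nonnegative and is proper modulo $K^c$. So $F\ge0$, and a ray with $F=0$ stays a bounded distance from the orbit $K^c\cdot0$. This orbit is geodesically convex, so the distance is a convex function of $t$, and hence it vanishes. The ray is thus generated by a Hamiltonian of $K$. This Hamiltonian is $T$-invariant, so the ray is generated by $G$. For $n=1$, condition $(*)$ therefore reduces to semistability of $p$.

When $n=1$ and $W_p(h)=0$, we have $W_p'(h)=(m-2)a_1^m\Delta h(p^h)$. By \cite[Section 2]{Sz15}, the hypothesis of \cite[Theorem 1]{Sz15} implies that $p$ is semistable, and that $\Delta h(p^h)>0$ for all nonzero $h\in\gp$ with $h(p^h)=0$. That theorem is thus a special case of Corollary~\ref{cor:second}.

\subsection{Fano manifolds}
\begin{proof}[Proof of Corollary~\ref{cor:Fano}]
To begin with we define rays, $F$ and $W_p$ using the trivial torus. Let $\ell$ be a ray with $F(\ell)\le0$. By Berman-Boucksom-Jonsson~\cite{BBJ} and Li~\cite{Li}, a ray of finite slope is the maximal ray of a non-Archimedean potential $\phi$. This potential is nonconstant, has energy $E(\phi)=0$, and with a suitable normalization of time it satisfies
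\[ V^{-1}F(\ell)\ge\int(A+\phi)\,d\mathrm{MA}(\phi). \]
By its definition in terms of generic Lelong numbers, $\phi(c\cdot\mathrm{ord}_x)\to w_x(\ell)$ as $c\to\infty$.

By \cite{BJ} we have $S(v)=\sup_\psi\big(E(\psi)-\psi(v)\big)$, the supremum being over psh potentials. Hence $\phi\ge-S$, while K-semistability gives $A\ge S$. It follows that $F(\ell)=0$, and that there is a nontrivial $v$ with $A(v)=S(v)=-\phi(v)<\infty$. In particular $\phi$ attains the supremum for this $v$.

Let $s\in H^0(M,-kK_M)$ be nonzero. The potential
\[ \psi=\max\big\{\phi,\ k^{-1}(\log|s|+v(s))-S(v)\big\} \]
satisfies $\psi\ge\phi$ and $\psi(v)=\phi(v)$. So $E(\psi)=E(\phi)$, which forces $\psi=\phi$. If $s(x)\ne0$, then evaluating at $c\cdot\mathrm{ord}_x$ gives $w_x(\ell)\ge v(s)/k-S(v)$. Thus $w_x(\ell)\ge\Lambda_x(v)-S(v)$, and the hypothesis implies that $W_p(\ell)>0$.

A nontrivial torus fixing $p$ would generate two rays with $F=0$ and opposite weights. So $T$ is indeed trivial. Theorem~\ref{thm:main} gives an extremal metric, and its scalar curvature is constant.

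Now suppose that $\mathrm{Aut}_0(M_0)$ is a torus. A divisorial valuation with $A=S$ defines a special test-configuration with K-semistable central fiber \cite{BX,LWX}. This is a map from $[\mathbf{A}^1/\mathbf{G}_m]$ to the K-moduli stack, with image in the fiber over the point $M_0$ of the good moduli space. By \cite{ABHLX,AHR}, this fiber is the quotient of an affine scheme by $\mathrm{Aut}(M_0)$. So the test-configuration is determined by a one-parameter subgroup of the torus $\mathrm{Aut}_0(M_0)$. Up to scaling there are therefore only countably many such valuations $v'$.

Let $\Lambda(v')$ be the supremum of $v'(s)/k$ over all nonzero sections. For very general $x$ we have $\Lambda_x(v')=\Lambda(v')$ for all of these $v'$, and $\Lambda(v')\ge\frac{m+1}{m}S(v')$ by Fujita~\cite{Fuj}. An arbitrary $v$ with $A(v)=S(v)<\infty$ is quasi-monomial \cite{BLX}. By \cite{LXZ}, it is a limit of divisorial valuations $v'$ with $A(v')=S(v')$, taken inside the simplicial cone containing $v$ in its interior. So for any $\eta>0$ we can choose $v'$ with $(1-\eta)v\le v'\le(1+\eta)v$. Hence $\Lambda_x(v)\ge\frac{m+1}{m}S(v)>S(v)$, as required.
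\end{proof}

\end{document}
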